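\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cR}{\mathcal R}

\title{A short proof of persistence and permanence\\ for endotactic mass-action and power-law systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A dynamical system on the positive orthant is permanent if its solutions eventually obey common positive lower and upper bounds. Craciun, Nazarov and Pantea proved that two-species endotactic mass-action and power-law systems are permanent, with rate parameters that may vary in time between positive bounds. We give a short, self-contained proof of this theorem that needs neither an invariant region nor a Lyapunov function. It rests on one lemma about the maxima of linear functions on compact sets, applied first to arcs of a trajectory and then to its $\omega$-limit set. The number of species plays no role, so the same proof gives their Extended Permanence Conjecture.
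\end{abstract}

\section{Introduction}
The rate parameters of a chemical or ecological model are rarely known, and they need not be constant. One therefore looks for conclusions about the dynamics that follow from the network of interactions alone. This is the point of view of Chemical Reaction Network Theory \cite{Feinberg,HJ}.

Two such conclusions are \emph{persistence}, which says that each concentration stays away from zero along a positive trajectory, and \emph{permanence}, which says that all positive trajectories with the same conserved quantities eventually lie in one compact subset of the open orthant. Craciun, Nazarov and Pantea \cite{CNP} introduced the class of \emph{endotactic} networks, which includes the weakly reversible ones. They called a system \emph{$\kappa$-variable} if its rate parameters vary between positive bounds, and proposed the following.

\smallskip
\noindent\textsc{Extended Permanence Conjecture.} \emph{If a network is endotactic, then all of its $\kappa$-variable mass-action or power-law systems are permanent.}
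\smallskip

Their main theorem is the case of two species \cite[Theorems 6.2 and 6.4]{CNP}. To prove it they build a polygon one vertex at a time, check by cases that it is invariant, place it in a nested family of polygons, and apply nonsmooth calculus to the resulting Lyapunov function.

In this paper we prove that theorem in a different way (Theorems \ref{thm:pers} and \ref{thm:perm}). We show that on \emph{any} compact set that reaches far enough towards the boundary of the orthant or towards infinity, some linear function attains its maximum at a point where the flow strictly decreases it. This cannot happen on an arc of a trajectory, except at its initial point, and it cannot happen on an $\omega$-limit set. The whole proof is in sections \ref{sec:direction} and \ref{sec:main}. We write it for any number of species, since this costs nothing, and so obtain the conjecture in full. We are not aware of an earlier proof in that generality. The argument is by contradiction and gives no explicit bounds.

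Invariant regions in the spirit of \cite{CNP} were later used by Pantea \cite{Pantea} for two-dimensional stoichiometric subspaces, by Brunner and Craciun \cite{BC} for a wider class of planar systems, and in Craciun's approach through toric differential inclusions \cite{Craciun,CD}. A second line of work combines the entropy function with comparisons of monomials along sequences. It includes Anderson's theorem on a single linkage class \cite{Anderson} and the permanence of strongly endotactic systems, due to Gopalkrishnan, Miller and Shiu \cite{GMS}; see also \cite{BH}. These results do not cover all two-species endotactic networks, but we borrow their use of sequences.

The work closest to ours is that of OpenAI, which proves boundedness and persistence \cite{OAI1} and permanence \cite{OAI2} for weakly reversible systems with constant rates and any number of species. Its key step \cite[Lemma 2.1]{OAI1} constructs a minimum of finitely many affine functions whose active slope at each point approximates the vector of exponents of that point, within an arbitrary tolerance depending on the slope. Two ideas used below appear there first: matching a fixed slope with a vector of exponents, and treating the coordinates from the largest down while keeping as many of them small as possible. Our Lemma \ref{lem:direction} should be regarded as a dual form of that lemma. What is new is that the dual form has a brief direct proof and is all that the dynamics requires. Because we look for a single slope, there are no tolerances or offsets to choose, no local families to glue, and no passage between trapping sets of different scales.

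\section{Definitions and notation}
For $x\in\R^d_{>0}$ and $P\in\R^d$ we write $x^P=x_1^{P_1}\cdots x_d^{P_d}$. For $M\ge1$ we write $B(M)=[1/M,M]^d$.

\subsection{Reaction networks}
\begin{definition}
A \emph{reaction network} with $d$ species is a finite set $\cR$ of \emph{reactions} $P\to P'$, where $P\ne P'$ are points of $\R^d$. We call $P$ the \emph{source} of the reaction. The \emph{stoichiometric subspace} $S$ is the span of the vectors $P'-P$, and the \emph{positive compatibility class} of $a\in\R^d_{>0}$ is $\Sigma_a=(a+S)\cap\R^d_{>0}$.
\end{definition}

In chemistry $P$ and $P'$ have nonnegative integer entries. By allowing real entries we include the power-law systems of \cite[section 8.2]{CNP} throughout.

\subsection{$\kappa$-variable systems}
\begin{definition}
Let $0<\eta<1$. A \emph{$\kappa$-variable system} for $\cR$ is an equation on $\R^d_{>0}$ of the form
\begin{equation}\label{eq:ode}
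\dot c(t)=\sum_{P\to P'\in\cR}\kappa_{P\to P'}(t)\,c(t)^P\,(P'-P),
\end{equation}
where the functions $\kappa_{P\to P'}:[0,\infty)\to[\eta,1/\eta]$ are measurable.
\end{definition}

Solutions are locally absolutely continuous and satisfy \eqref{eq:ode} almost everywhere; this covers the piecewise differentiable rates of \cite{CNP}. A solution remains in $\Sigma_{c(0)}$, and it exists for all $t\ge0$ unless it leaves every compact subset of $\R^d_{>0}$. For $w\in\R^d$ put
\[
F_w(x)=\max_{\kappa\in[\eta,1/\eta]^{\cR}}\ \sum_{P\to P'\in\cR}\kappa_{P\to P'}\,x^P\;w\cdot(P'-P).
\]
This function is continuous on $\R^d_{>0}$, and every solution satisfies, almost everywhere,
\begin{equation}\label{eq:F}
w\cdot\dot c(t)\le F_w(c(t)).
\end{equation}

\subsection{Persistence and permanence}
\begin{definition}
Suppose that all solutions of \eqref{eq:ode} exist for all $t\ge0$. The system is \emph{persistent} if $\liminf_{t\to\infty}c_i(t)>0$ for every solution and every $i$. It is \emph{permanent} if for each positive compatibility class there is $\epsilon>0$ such that every solution in that class satisfies
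\[
\epsilon<\liminf_{t\to\infty}c_i(t)\le\limsup_{t\to\infty}c_i(t)<1/\epsilon\qquad(i=1,\dots,d).
\]
\end{definition}

\section{An illustrative example}
This section is motivation only. The network $X\rightleftharpoons Y$, $2X\rightleftharpoons3X$ gives the following equations for $c=(x,y)$:
\[
\dot x=-\kappa_1x+\kappa_2y+\kappa_3x^2-\kappa_4x^3,\qquad \dot y=\kappa_1x-\kappa_2y.
\]
Fix $w$ and consider points with $x=M^{w_1+o(1)}$ and $y=M^{w_2+o(1)}$, where $M\to\infty$. For $w=(-1,-2)$ we have $w\cdot\dot c=-\kappa_1x+\kappa_2y-\kappa_3x^2+\kappa_4x^3$. For $w=(-1,-1)$ the first pair of reactions drops out and $w\cdot\dot c=-\kappa_3x^2+\kappa_4x^3$. In each case the first term dominates, so $w\cdot\dot c<0$. Thus a trajectory cannot set a new record for $w\cdot c$ at a point whose vector of exponents is $w$. We will show that trajectories which go arbitrarily far out would have to set such records for some $w$.

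It matters that $w$ does not move with $M$. At the point $(1/M,2/M)$ the moving vector $w=(\log x,\log y)$ gives $w\cdot\dot c=(\kappa_1-2\kappa_2)M^{-1}\log2+O(M^{-2}\log M)$, which can be positive. This is why the entropy function, whose gradient is that vector, does not settle the problem.

\section{Endotactic networks}
For $w\in\R^d$ let $\cR_w$ be the set of reactions with $w\cdot(P'-P)\ne0$.

\begin{definition}\label{def:endo}
The network $\cR$ is \emph{endotactic} if, for every $w$, each reaction $P\to P'$ that maximizes $w\cdot P$ over $\cR_w$ satisfies $w\cdot(P'-P)<0$.
\end{definition}

This is the parallel sweep test of \cite[section 4]{CNP}, with sweep direction $-w$. A network is \emph{weakly reversible} if each reaction lies on a directed cycle. The next observation, also from \cite{CNP}, is needed only for the applications.

\begin{lemma}\label{lem:wr}
Weakly reversible networks are endotactic.
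\end{lemma}
\begin{proof}
Suppose $w\cdot P'>w\cdot P$, and follow a directed path from $P'$ back to $P$. The first reaction $Q\to Q'$ on it with $w\cdot Q'<w\cdot Q$ belongs to $\cR_w$ and has $w\cdot Q\ge w\cdot P'>w\cdot P$. So $P\to P'$ is not a maximizer.
\end{proof}

\section{Construction of a supporting direction}\label{sec:direction}
This section involves no dynamics. Let $K_1,K_2,\dots$ be nonempty compact sets with $K_n\subseteq B(M_n)$, where $1<M_n\to\infty$.

To avoid repeated passage to subsequences, fix a nonprincipal ultrafilter $\mathcal U$ on the positive integers. Every sequence in $[-\infty,\infty]$ has a limit along $\mathcal U$, and ``for almost all $n$'' will mean for all $n$ in some member of $\mathcal U$. The \emph{degree} of a sequence $\alpha$ of nonnegative numbers is
\[
\deg\alpha=\lim_{\mathcal U}\frac{\log\alpha_n}{\log M_n}\in[-\infty,\infty],\qquad\text{where }\log0=-\infty.
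\]
Two rules follow at once from the definition:
\begin{itemize}
\item[(D1)] $\deg(\lambda\alpha+\mu\beta)=\max(\deg\alpha,\deg\beta)$ for constants $\lambda,\mu>0$.
\item[(D2)] If $\deg\alpha<\deg\beta$, then $\alpha_n<\beta_n$ for almost all $n$. Hence $\alpha\le\beta$ implies $\deg\alpha\le\deg\beta$.
\end{itemize}

A \emph{selection} is a sequence $x$ of points $x(n)\in K_n$. We operate on selections term by term. For instance, $x_i$ is the sequence of $i$th coordinates, and $\deg x_i\in[-1,1]$. For $w\in\R^d$, the \emph{gap} $g_w(x)$ is the nonnegative sequence
\[
g_w(x)_n=\max_{z\in K_n}w\cdot z-w\cdot x(n).
\]

\begin{lemma}\label{lem:direction}
There is $w\in\R^d$ such that every selection $x$ with $g_w(x)=0$ satisfies $\deg x_i=w_i$ for all $i$.
\end{lemma}

The idea is to start with all entries of $w$ equal and large, lower them together, and freeze an entry when it meets the degree of its coordinate. Below, $I$ is the set of entries still moving and $q$ is their common value. The stopping level is an infimum, as in Tarski's fixed point theorem \cite{Tarski}.

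\begin{proof}
For $w\in\R^d$, $I\subseteq\{1,\dots,d\}$ and $q\in\R$, consider the set of selections
\[
N(w,I,q)=\{x:\ \deg g_w(x)<q\ \text{ and }\ \deg x_i<q\text{ for all }i\in I\}.
\]
Call $(w,I,q)$ \emph{good} if $w_i=q$ for all $i\in I$, the set $N(w,I,q)$ is nonempty, and each of its members has $\deg x_j=w_j$ for all $j\notin I$. The triple $((2,\dots,2),\{1,\dots,d\},2)$ is good, since selections with zero gap exist. A good triple with $I=\emptyset$ proves the lemma. It therefore suffices to turn a good triple with $I\ne\emptyset$ into one with a smaller $I$.

Let $w(s)$ be the vector $w$ with its entries in $I$ replaced by $s$, so that $w(q)=w$. Write
\[
g_s=g_{w(s)},\qquad \sigma(x)=\sum_{i\in I}x_i,\qquad D_s(x)=\deg\bigl(g_s(x)+\sigma(x)\bigr).
\]
By (D1), the set $N_s=N(w(s),I,s)$ consists of the selections with $D_s(x)<s$. For $r<s$ the sequence $g_s(x)+(s-r)\sigma(x)-g_r(x)$ does not depend on $x$, because $w(s)\cdot x-w(r)\cdot x=(s-r)\sigma(x)$. Since $g_r(x)\ge0$, any two selections satisfy
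\[
g_s(y)+(s-r)\sigma(y)\le g_s(x)+(s-r)\sigma(x)+g_r(y).
\]
Taking degrees, we get
\begin{equation}\label{eq:key}
D_s(y)\le\max\bigl(D_s(x),\,\deg g_r(y)\bigr)\qquad(r<s).
\end{equation}

\emph{Lowering.} The set $T=\{s:N_s\ne\emptyset\}$ contains $q$, and it is bounded below by $-1$ because $I\neq\emptyset$. It has no least element. Indeed, given $x\in N_s$, choose $r$ with $D_s(x)<r<s$ and $y$ with $g_r(y)=0$. Then \eqref{eq:key} gives $\deg\sigma(y)<r$, so $y\in N_r$.

From now on let $r=\inf T$, so that $r\notin T$. If $\deg g_r(y)<r$, then $y\in N_s$ for every $s\in T$, by \eqref{eq:key} with any $x\in N_s$. Taking $s=q$, and then letting $s\to r$ within $T$, we obtain
\begin{equation}\label{eq:stop}
\deg g_r(y)<r\quad\Longrightarrow\quad \deg y_j=w_j\ \ (j\notin I)\quad\text{and}\quad\deg y_i\le r\ \ (i\in I).
\end{equation}

\emph{Freezing.} Choose a maximal subset $J\subseteq I$ with $N(w(r),J,r)\ne\emptyset$. The empty set has this property, and $I$ does not because $r\notin T$. So $J$ exists and $J\ne I$. Every $y\in N(w(r),J,r)$ satisfies the conclusion of \eqref{eq:stop}. Moreover $\deg y_i=r$ for $i\in I\setminus J$, since otherwise $i$ could be added to $J$. Hence $(w(r),J,r)$ is good.
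\end{proof}

\section{Endotactic $\kappa$-variable systems: persistence and permanence}\label{sec:main}
Fix an endotactic network $\cR$ and $0<\eta<1$. The next lemma combines Lemma \ref{lem:direction} with a dominant-monomial estimate of the kind used in \cite[Lemma 6.1]{CNP}.

\begin{lemma}\label{lem:inward}
For each $a\in\R^d_{>0}$ there is a number $M(a)\ge1$ with the following property. If a compact set $K\subseteq\Sigma_a$ is not contained in $B(M(a))$, then there are $w\in\R^d$ and $p\in K$ with
\begin{equation}\label{eq:inward}
w\cdot p=\max_{z\in K}w\cdot z,\qquad p\ne a,\qquad F_w(p)<0.
\end{equation}
\end{lemma}

\begin{proof}
Otherwise, for each $n\ge1$ there is a compact set $K_n\subseteq\Sigma_a$, not contained in $B(n)$, for which no such $w$ and $p$ exist. Let $M_n>n$ be the least number with $K_n\subseteq B(M_n)$, and take $w$ from Lemma \ref{lem:direction}.

Each $K_n$ has a point with a coordinate equal to $M_n$ or $1/M_n$, so some selection $y$ has $\max_i|\deg y_i|=1$. Since $g_0(y)=0$, it follows that $w\ne0$.

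Choose a selection $x$ with $g_w(x)=0$, so that $\deg x_i=w_i$ for all $i$. The constant sequence $a_i$ has degree $0$. By (D2), for almost all $n$ the difference $x_i(n)-a_i$ has the sign of $w_i$ whenever $w_i\ne0$, and therefore
\[
w\cdot(x(n)-a)>0.
\]
This shows that $x(n)\ne a$. As $x(n)-a\in S$, it also shows that $\cR_w\ne\emptyset$.

Let $Q\to Q'$ be a reaction that maximizes $w\cdot Q$ over $\cR_w$. By Definition \ref{def:endo} we have $w\cdot(Q'-Q)<0$, and every reaction with $w\cdot(P'-P)>0$ has $w\cdot P<w\cdot Q$. Discarding the other negative terms of $F_w$ gives
\[
F_w(x)\le\frac1\eta\sum_{w\cdot(P'-P)>0}x^P\;w\cdot(P'-P)\ -\ \eta\,x^Q\,|w\cdot(Q'-Q)|.
\]
Since $\deg x^P=w\cdot P$ for every $P\in\R^d$, the sum has smaller degree than the term subtracted from it. Hence $F_w(x(n))<0$ for almost all $n$. So for some $n$ the vector $w$ and the point $p=x(n)$ satisfy \eqref{eq:inward} with $K=K_n$, a contradiction.
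\end{proof}

The number $M(a)$ depends only on $\cR$, $\eta$ and $a$, and not on the rate functions.

\subsection{Persistence}
We first apply Lemma \ref{lem:inward} to arcs of a trajectory.

\begin{theorem}\label{thm:pers}
Every solution $c$ of an endotactic $\kappa$-variable system exists for all $t\ge0$ and stays in $B(M(a))$, where $a=c(0)$. In particular, the system is persistent and its trajectories are bounded.
\end{theorem}

\begin{proof}
Suppose that some arc $K=c([0,t_1])$ is not contained in $B(M(a))$, and take $w$ and $p=c(t_0)$ as in \eqref{eq:inward}, with $t_0\le t_1$. Then $t_0>0$, because $p\ne a$. By continuity, $F_w(c(t))<0$ on some interval $[t_0-\tau,t_0]$ with $0<\tau<t_0$. Now \eqref{eq:F} gives $w\cdot c(t_0-\tau)>w\cdot p$, contrary to the maximality of $w\cdot p$. So the solution never leaves the compact set $B(M(a))$, and hence exists for all time.
\end{proof}

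\subsection{Permanence}
We now apply the same lemma to $\omega$-limit sets.

\begin{theorem}\label{thm:perm}
Every endotactic $\kappa$-variable system is permanent. More precisely, for each $a\in\R^d_{>0}$, all solutions in $\Sigma_a$ satisfy
\[
1/M(a)\le\liminf_{t\to\infty}c_i(t)\le\limsup_{t\to\infty}c_i(t)\le M(a)\qquad(i=1,\dots,d).
\]
\end{theorem}

\begin{proof}
By Theorem \ref{thm:pers}, a solution $c$ in $\Sigma_a$ stays in a compact subset of $\Sigma_a$. Therefore $c$ is Lipschitz on $[0,\infty)$, and the set $K$ of its limit points as $t\to\infty$ is a nonempty compact subset of $\Sigma_a$. We must show that $K\subseteq B(M(a))$.

If not, take $w$ and $p$ as in \eqref{eq:inward}, and times $t_n\to\infty$ with $c(t_n)\to p$. Choose $\gamma>0$ and a ball around $p$ on which $F_w\le-\gamma$. Since $c$ is Lipschitz, there is $\tau>0$ such that $c([t_n-\tau,t_n])$ lies in this ball for all large $n$. By \eqref{eq:F},
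\[
w\cdot c(t_n-\tau)\ge w\cdot c(t_n)+\gamma\tau.
\]
Any limit point $z$ of the sequence $c(t_n-\tau)$ then belongs to $K$ and has $w\cdot z\ge w\cdot p+\gamma\tau$, contrary to the maximality of $w\cdot p$.
\end{proof}

For $d=2$, Theorems \ref{thm:pers} and \ref{thm:perm} contain Theorems 6.2 and 6.4 of \cite{CNP}, together with their power-law versions.

\section{The Global Attractor Conjecture}
A mass-action system with constant rates is \emph{complex-balanced} if, at some positive state, the total rate of the reactions entering each vertex $P$ of the network equals the total rate of those leaving it. We use the following classical facts about such systems \cite{Feinberg,HJ}. The network is weakly reversible. Each positive compatibility class $\Sigma$ contains exactly one equilibrium $c^*$. The function $V(x)=\sum_ix_i(\log(x_i/c_i^*)-1)$ has strictly negative derivative along the flow at every other point of $\Sigma$.

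The Global Attractor Conjecture is the statement below. Its three-species case is derived in \cite[section 7]{CNP} by intersecting cylinders over three polygons. For the general case see \cite{Craciun,OAI1} and the account in \cite{LH}. Here it follows by the standard argument.

\begin{corollary}
Every positive solution of a complex-balanced system converges to the equilibrium in its positive compatibility class.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:wr} and Theorem \ref{thm:pers}, the solution stays in a compact subset of $\Sigma$. By LaSalle's invariance principle, the derivative of $V$ along the flow vanishes on its $\omega$-limit set. That set is therefore $\{c^*\}$.
\end{proof}

\section{A power-law example}
For real numbers $\alpha<\beta$, consider the three-species system
\[
\dot x=\kappa_3z-\kappa_1x+\kappa_4x^{\alpha}-\kappa_5x^{\beta},\qquad
\dot y=\kappa_1x-\kappa_2y,\qquad
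\dot z=\kappa_2y-\kappa_3z,
\]
with $\kappa_i=\kappa_i(t)\in[\eta,1/\eta]$. Its network consists of the cycle $X\to Y\to Z\to X$ and the two reactions $\alpha X\to(\alpha+1)X$ and $\beta X\to(\beta-1)X$, and in general it is not weakly reversible. A reaction of the cycle with $w\cdot(P'-P)>0$ cannot maximize $w\cdot P$ over $\cR_w$, by the proof of Lemma \ref{lem:wr}. If one of the last two reactions has $w\cdot(P'-P)>0$, then the other lies in $\cR_w$ and has a larger value of $w\cdot P$. So the network is endotactic. Since $S=\R^3$, Theorem \ref{thm:perm} gives a single compact subset of $\R^3_{>0}$ that eventually contains every positive solution, for every choice of the rate functions.

\end{document}
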